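\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{letterapp}{Application}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Mat}{\mathbf{M}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
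\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\begin{document}

\title{Bicentralizer flows for arbitrary unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a $\sigma$-finite type $\III_1$ factor. The relative bicentralizer flow of Ando, Haagerup, Houdayer and Marrakchi comes from one kind of representation of the unitary group $\cU(N)$, namely conjugation on $\rL^2(M)$ for an inclusion $N\subset M$ with expectation. We construct this flow for every continuous unitary representation of $\cU(N)$. We show that it is part of a finer invariant, a spectral measure on the finite configurations of real numbers, which classifies the representation generated by the bicentralizer. We also find the optimal rate in the asymptotic commutation relations. As applications, we determine all invariant positive definite kernels on the state space of $N$ and we prove that the automorphism group of the hyperfinite type $\III_1$ factor is of type I. The proofs do not use the recent solutions of Connes' bicentralizer problem, and they contain a short new one.
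\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Throughout the paper, $N$ is a $\sigma$-finite factor of type $\III_1$ and $\cS$ is the set of its faithful normal states, with the norm topology. Take $\varphi\in\cS$ and an inclusion $N\subset M$ with a faithful normal conditional expectation. The \emph{relative bicentralizer} $\rB(N\subset M,\varphi)$ \cite{Co85,Ha85,Mas03} consists of those $x\in M$ such that $a_nx-xa_n\to0$ strongly for every bounded sequence $(a_n)_n$ in $N$ with $\|a_n\varphi-\varphi a_n\|\to0$. Ando, Haagerup, Houdayer and Marrakchi \cite[Theorem A]{AHHM18} constructed isomorphisms $\beta_{\psi,\varphi}$ between the relative bicentralizers of different states, and a flow $\beta^\varphi$ of $\R^*_+$ compatible with them. For bounded sequences, these maps satisfy
\begin{equation}\label{eq:AHHM}
\begin{aligned}
\|a_n\varphi-\psi a_n\|\to0\quad&\Rightarrow\quad a_nx-\beta_{\psi,\varphi}(x)a_n\to0\quad\ast\text{-strongly},\\
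\|a_n\varphi-\lambda\varphi a_n\|\to0\quad&\Rightarrow\quad a_nx-\beta^\varphi_\lambda(x)a_n\to0\quad\ast\text{-strongly}.
\end{aligned}
\end{equation}

Much has been proved since then. Marrakchi showed that the flow is ergodic for irreducible inclusions \cite{Ma18,Ma26}, and he conjectured a formula for the relative bicentralizer in terms of the continuous core \cite{Ma23}. Houdayer and Marrakchi \cite{HM26} solved Connes' bicentralizer problem by proving $\rB(N\subset N,\varphi)=\C1$, which Haagerup \cite{Ha85} had obtained for amenable $N$. Marrakchi's conjecture was then proved by OpenAI \cite{OAI26}, by means of an exact commutation relation between $N$ and the relative bicentralizer, and independently by Zhou \cite{Zh26}.

These results describe the action of the unitary group $\cU(N)$ by conjugation on $\rL^2(M)$. Our aim is to dispense with the algebra $M$. Give $\cU(N)$ the strong topology, and let \emph{representation} mean continuous unitary representation. We define the \emph{bicentralizer space} of a representation $\pi$ of $\cU(N)$ on $H$ by
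$$\rB(\pi,\varphi)=\{\eta\in H\mid \pi(u_n)\eta\to\eta\text{ whenever }u_n\in\cU(N)\text{ and }\|u_n\varphi-\varphi u_n\|\to0\}.$$

To describe it, let $\Sigma=\bigsqcup_{k\geq0}\R^k/\mathfrak S_k$ be the space of finite configurations $\bt=\{t_1,\dots,t_k\}$ of real numbers, counted with multiplicity. Write $\xi_\psi\in\rL^2(N)^+$ for the vector of a state $\psi$, and put
$$c_t(\psi_1,\psi_2)=\langle\xi_{\psi_1}[\rD\psi_1:\rD\psi_2]_t,\xi_{\psi_2}\rangle,\qquad c_\bt=c_{t_1}\cdots c_{t_k}.$$
Formally, $c_t(\psi_1,\psi_2)=\operatorname{tr}(\psi_1^{1/2+\ri t}\psi_2^{1/2-\ri t})$. Every representation extends by continuity to the isometries of $N$ (see the proof of Proposition \ref{prop:multi}). For a co-isometry $v$, we put $\pi(v)=\pi(v^*)^*$.

\begin{letterthm}\label{thm:A}
Let $\pi$ be an arbitrary representation of $\cU(N)$ and let $\varphi\in\cS$.
\begin{itemize}
\item[$(\rm i)$] For each $\psi\in\cS$, there is a unitary $\beta_{\psi,\varphi}:\rB(\pi,\varphi)\to\rB(\pi,\psi)$ such that, for $u_n\in\cU(N)$ and $\eta\in\rB(\pi,\varphi)$,
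$$\|u_n\varphi-\psi u_n\|\to0\quad\Rightarrow\quad\pi(u_n)\eta\to\beta_{\psi,\varphi}\eta.$$
These unitaries satisfy $\beta_{\psi_2,\psi_1}\beta_{\psi_1,\varphi}=\beta_{\psi_2,\varphi}$.

\item[$(\rm ii)$] There is a unique projection valued measure $P^\varphi$ on $\Sigma$, acting on $\rB(\pi,\varphi)$, such that
$$\langle\beta_{\psi_1,\varphi}\eta,\beta_{\psi_2,\varphi}\zeta\rangle=\int_\Sigma c_\bt(\psi_1,\psi_2)\,\rd\langle P^\varphi(\bt)\eta,\zeta\rangle$$
for all $\psi_1,\psi_2\in\cS$ and $\eta,\zeta\in\rB(\pi,\varphi)$. The unitary $\beta_{\psi,\varphi}$ carries $P^\varphi$ to $P^\psi$.

\item[$(\rm iii)$] Define the \emph{bicentralizer flow} and the \emph{degree} by
$$\beta_\lambda^\varphi=\int_\Sigma\lambda^{\ri(t_1+\dots+t_k)}\,\rd P^\varphi(\bt),\qquad\deg=\int_\Sigma k\,\rd P^\varphi(\bt).$$
For $0<\lambda\leq1$, co-isometries $v_n\in N$ and $\eta\in\rB(\pi,\varphi)$, we have
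$$\|v_n\varphi-\lambda\varphi v_n\|\to0\quad\Rightarrow\quad\pi(v_n)\eta\to\lambda^{\deg/2}\beta^\varphi_\lambda\eta.$$

\item[$(\rm iv)$] Up to unitary equivalence, $P^\varphi$ is a complete invariant of the subrepresentation generated by $\rB(\pi,\varphi)$, and every projection valued measure on $\Sigma$ occurs. The irreducible representations with nonzero bicentralizer space are parametrized by $\Sigma$, and for each of them this space has dimension one.
\end{itemize}
\end{letterthm}

The maps in \eqref{eq:AHHM} are a special case in which $\deg=1$, so that $P^\varphi$ is just the spectral measure of the flow. In higher degree, the flow only sees the sum $t_1+\dots+t_k$, while $P^\varphi$ sees each term. The classification in item $(\rm iv)$ is the same for all type $\III_1$ factors, although $\cU(N)$ has at least one representation for each $N$-$N$-bimodule.

The key new ingredient is a regularization lemma (Lemma \ref{lem:lip}). It says that the vectors satisfying a Lipschitz estimate $\|\pi(u)\eta-\eta\|\leq R\|u\xi_\varphi-\xi_\varphi u\|$ are dense in $\rB(\pi,\varphi)$. Together with the Connes--St\o rmer transitivity theorem \cite{CS76}, it quickly gives the structure of the bicentralizer space of a bimodule (Theorem \ref{thm:bim}). The statement of that theorem is known in substance: for $\rL^2(N)$ it is the theorem of \cite{HM26}, and for $\rL^2(M)$ it is the commutation relation of \cite{OAI26}. Our proof needs neither ultraproducts nor ergodicity of the flow. To reach all representations, we use ideas of Olshanski \cite{Ol78}, Ando--Choi \cite{AC86} and Arveson \cite{Ar87} to reduce to spaces with several left and right actions. We then prove that a vector in the bicentralizer space forces these actions to be matched in pairs.

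\subsection*{The optimal rate}

The relations \eqref{eq:AHHM} come with no rate of convergence. Our second theorem computes the rate, up to universal constants, for every vector of every representation. For $\eta\in H$, $\delta>0$ and $\bt\in\Sigma$, put
$$\Omega_\eta(\delta)=\sup\{\|\pi(u)\eta-\eta\|\mid u\in\cU(N),\ \|u\xi_\varphi-\xi_\varphi u\|\leq\delta\},\qquad\cE(\bt)=\sum_{i=1}^k(1+4t_i^2).$$

\begin{letterthm}\label{thm:B}
Let $\pi$ be a representation of $\cU(N)$ on $H$ and let $\eta\in H$. Denote by $\eta_0$ the projection of $\eta$ on $\rB(\pi,\varphi)$, put $\mu=\langle P^\varphi(\cdot)\eta_0,\eta_0\rangle$ and
$$\Theta_\eta(\delta)=\|\eta-\eta_0\|^2+\int_\Sigma\min(1,\delta^2\cE)\,\rd\mu.$$
Then $\frac34\Theta_\eta(\delta)\leq\Omega_\eta(\delta)^2\leq5\,\Theta_\eta(\delta)$ for all $\delta>0$. When $\eta\in\rB(\pi,\varphi)$, we have the exact formula
$$\sup_{\delta>0}\frac{\Omega_\eta(\delta)^2}{\delta^2}=\lim_{\delta\to0}\frac{\Omega_\eta(\delta)^2}{\delta^2}=\int_\Sigma\cE\,\rd\mu\in[0,\infty].$$
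\end{letterthm}

In the setting of \cite{AHHM18}, we obtain the following sharp form of \eqref{eq:AHHM}. States on $N$ are extended to $M$ by a fixed expectation.

\begin{lettercor}\label{cor:C}
Let $N\subset M$ be an inclusion with expectation, and let $\pi$ be conjugation on $\rL^2(M)$. Then $\rB(\pi,\varphi)$ is the closure of $\rB(N\subset M,\varphi)\xi_\varphi$, the degree equals $1$, and the unitaries of Theorem \ref{thm:A} implement the maps in \eqref{eq:AHHM}.

For $x\in\rB(N\subset M,\varphi)$, define a measure $\mu_x$ on $\R$ by $\varphi(x^*\beta_\lambda^\varphi(x))=\int\lambda^{\ri t}\,\rd\mu_x(t)$, and put $C(x)^2=\int(1+4t^2)\,\rd\mu_x(t)$. If $C(x)<\infty$, then for all $a\in N$, $\psi\in\cS$ and $\lambda>0$,
$$\big\|ax\xi_\varphi-\lambda^{1/2}\beta_{\psi,\varphi}(\beta^\varphi_\lambda(x))\xi_\psi a\big\|\leq C(x)\,\|a\xi_\varphi-\lambda^{1/2}\xi_\psi a\|.$$
For every $x$, the inequality fails with any constant smaller than $C(x)$.
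\end{lettercor}

No bound on the operator norm of $a$ is needed here. The elements with $C(x)<\infty$ are strongly dense in $\rB(N\subset M,\varphi)$, as one sees by smoothing along the flow.

\subsection*{Positive definite kernels on the state space}

Schoenberg \cite{Sc42} proved that the continuous invariant positive definite kernels on the unit sphere of an infinite dimensional real Hilbert space are the power series in the inner product with summable nonnegative coefficients. Theorem \ref{thm:A} gives the analogue for the state space of $N$.

\begin{lettercor}\label{cor:D}
Let $\kappa:\cS\times\cS\to\C$ be continuous and invariant under simultaneous unitary conjugation. Then $\kappa$ is positive definite if and only if $\kappa=\int_\Sigma c_\bt\,\rd\mu(\bt)$ for a finite positive measure $\mu$ on $\Sigma$, which is then unique. In particular, such a positive definite kernel is invariant under all automorphisms of $N$.
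\end{lettercor}

Commutative counterparts of the kernels $c_t$ appear in Neretin's work on the group of nonsingular transformations \cite{Ne13}.

\subsection*{Representations of the automorphism group of $R_\infty$}

Give $\Aut(N)$ the $u$-topology, and let $U_\alpha$ be the standard implementation of $\alpha\in\Aut(N)$. For $t\in\R$, the formula
$$\Pi_t(\alpha)\zeta=(U_\alpha\zeta)[\rD(\varphi\circ\alpha^{-1}):\rD\varphi]_t$$
defines a representation of $\Aut(N)$ on $\rL^2(N)$. For the hyperfinite type $\III_1$ factor $R_\infty$, these representations generate all the others.

\begin{letterapp}\label{app:aut}
Every representation of $\Aut(R_\infty)$ generates a type {\rm I} von Neumann algebra. Every irreducible representation of $\Aut(R_\infty)$ is contained in $\Pi_{t_1}\otimes\dots\otimes\Pi_{t_k}$ for a unique $\bt\in\Sigma$.
\end{letterapp}

This parallels the theorem of Kirillov and Olshanski for $\cU(\ell^2)$ \cite{Ki73,Ol78}. For the hyperfinite $\II_1$ factor, the tensor powers of the standard representation of the automorphism group were decomposed by Nessonov and Sinel'shchikov \cite{NS22}. The point of Application \ref{app:aut} is that no other irreducible representations exist.

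\subsection*{Open question}

Item $(\rm i)$ of Theorem \ref{thm:A} holds, with the same proof, for isometric representations on Banach spaces. The rest of our argument uses Hilbert space positivity, and we were unable to settle the following extension.

\begin{question}
Let $\cU(N)$ act continuously by linear isometries on a reflexive Banach space $X$. Let $F:\cS\to X$ and $G:\cS\to X^*$ be continuous and equivariant. Does $\langle F(\psi_1),G(\psi_2)\rangle$ depend only on the function $t\mapsto c_t(\psi_1,\psi_2)$?
\end{question}

{\hypersetup{linkcolor=black}\setcounter{tocdepth}{1}\tableofcontents}

\section{Preliminaries}

\subsection{Standard form and twisted bimodules}

We refer to \cite{Ha73,Ta03} for modular theory. Inner products are linear in the first variable. Fix $\varphi\in\cS$ and write $\xi=\xi_\varphi$, $\Delta=\Delta_\varphi$ and $\sigma=\sigma^\varphi$. We have $\Delta^{1/2}a\xi=\xi a$ for $a\in N$, and $\xi_{u\psi u^*}=u\xi_\psi u^*$. For $\omega,\omega'\in N_*^+$, the Araki--Powers--St\o rmer inequality reads
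\begin{equation}\label{eq:PS}
\|\xi_\omega-\xi_{\omega'}\|^2\leq\|\omega-\omega'\|\leq\|\xi_\omega-\xi_{\omega'}\|\,\|\xi_\omega+\xi_{\omega'}\|.
\end{equation}
The Connes--St\o rmer theorem states that \emph{every orbit of $\cU(N)$ in $\cS$ is dense} (see \cite{CS76}, and \cite{HS90} for nonseparable preduals).

A \emph{bimodule} is a Hilbert space $X$ with commuting normal unital left and right actions of $N$. We write $[a,\eta]=a\eta-\eta a$, and we denote by $\rB(X,\varphi)$ the bicentralizer space of the representation $\eta\mapsto u\eta u^*$. The sets
$$\cU_\delta=\{u\in\cU(N)\mid\|[u,\xi]\|\leq\delta\}$$
are stable under inversion and satisfy $\cU_\delta\,\cU_{\delta'}\subset\cU_{\delta+\delta'}$.

For $t\in\R$, let $\rL^2_t$ be the space $\rL^2(N)$ with the bimodule structure $a\cdot\zeta\cdot b=a\zeta\sigma_t(b)$. The Connes cocycle is strongly continuous as a function of the state. Hence
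$$\cS\ni\psi\mapsto\xi^t_\psi=\xi_\psi[\rD\psi:\rD\varphi]_t\in\rL^2_t$$
is continuous. This map is equivariant, and the chain rule gives $c_t(\psi_1,\psi_2)=\langle\xi^t_{\psi_1},\xi^t_{\psi_2}\rangle$. So every $c_\bt$ is a continuous invariant positive definite kernel, bounded by $1$. For $u\in\cU(N)$, we abbreviate $c_\bt(u)=c_\bt(u\varphi u^*,\varphi)$. Thus
\begin{equation}\label{eq:ct}
c_t(u)=\langle u\xi\sigma_t(u^*),\xi\rangle=\langle\Delta^{1/2+\ri t}u^*\xi,u^*\xi\rangle.
\end{equation}

A \emph{multimodule} is a Hilbert space $X$ with pairwise commuting normal unital left actions $\ell_1,\dots,\ell_k$ and right actions $r_1,\dots,r_{k'}$ of $N$, where $k,k'\geq0$. It carries the representation
$$\pi_X(u)=\ell_1(u)\cdots\ell_k(u)\,r_1(u^*)\cdots r_{k'}(u^*).$$
Let $Q$ be a projection valued measure on $\R^k$ acting on a Hilbert space $K$. The \emph{model} $\cM(Q)$ is the multimodule $\rL^2(N)^{\otimes k}\otimes K$ defined as follows. The operator $\ell_i(a)$ is left multiplication on the $i$th leg, and $r_i(b)=\int\rho_i(\sigma_{t_i}(b))\otimes\rd Q(t)$, where $\rho_i$ is right multiplication on the $i$th leg. In other words, $\cM(Q)$ is a direct sum of direct integrals of the multimodules $\rL^2_{t_1}\otimes\dots\otimes\rL^2_{t_k}$. For $\eta\in K$, the map
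\begin{equation}\label{eq:model}
\cS\ni\psi\mapsto\int\xi_\psi^{t_1}\otimes\dots\otimes\xi_\psi^{t_k}\otimes\rd Q(t)\eta\in\cM(Q)
\end{equation}
is continuous and equivariant. Therefore $\xi^{\otimes k}\otimes K\subset\rB(\pi_{\cM(Q)},\varphi)$.

\subsection{Approximate eigenoperators}

For $\lambda>0$, let $\cA_\lambda$ be the space of bounded sequences $(a_n)_n$ in $N$ with $\|a_n\xi-\lambda^{1/2}\xi a_n\|\to0$. We have $\cA_\lambda^*=\cA_{1/\lambda}$ and $\cA_\lambda\cA_\mu\subset\cA_{\lambda\mu}$. In particular, $\cA_1$ is a unital $\mathrm C^*$-algebra, so it is spanned by its unitaries. It is well known that a bounded sequence lies in $\cA_\lambda$ exactly when $\|a_n\varphi-\lambda\varphi a_n\|\to0$. For $\lambda=1$ this follows from \eqref{eq:PS} applied to unitaries, and the general case follows by considering $\varphi\oplus\lambda\varphi$ on $\Mat_2(N)$.

The next lemma is a sequential variant of \cite[Lemma 3.4]{AHHM18}. Our probability vectors always have positive entries.

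\begin{lem}\label{lem:eigen}
\leavevmode
\begin{itemize}
\item[$(\rm i)$] For every probability vector $p=(p_1,\dots,p_d)$, there are $(v_n^j)_n\in\cA_{p_j}$ with $v_n^iv_n^{j*}=\delta_{ij}1$ and $\sum_jv_n^{j*}v_n^j=1$.
\item[$(\rm ii)$] For every $\lambda>0$, there is a finite family $(w_n^j)_n\in\cA_\lambda$ with $\sum_jw_n^jw_n^{j*}=1$. We call it a \emph{$\lambda$-row}.
\item[$(\rm iii)$] For all $d\geq1$ and $\delta>0$, there is a unital copy of $\Mat_d(\C)$ in $N$ whose unitary group is contained in $\cU_\delta$.
\end{itemize}
\end{lem}

\begin{proof}
Choose isometries $s_1,\dots,s_d\in N$ with $\sum_js_js_j^*=1$, and put
\begin{equation}\label{eq:psip}
\psi_p=\sum_jp_j\,s_j\varphi s_j^*\in\cS,\qquad\text{so that}\qquad\xi_{\psi_p}=\sum_jp_j^{1/2}s_j\xi s_j^*.
\end{equation}
Take unitaries $u_n$ with $u_n\varphi u_n^*\to\psi_p$. Then $v_n^j=s_j^*u_n$ satisfies $(\rm i)$. Now let $p_j=1/d$ for all $j$. The matrix units $v_n^{i*}v_n^j$ define elements of $\cA_1$, which gives $(\rm iii)$. If $d>\lambda$, item $(\rm i)$ also provides co-isometries $(v_n)_n\in\cA_{\lambda/d}$, and $w_n^j=v_n^{j*}v_n$ gives $(\rm ii)$.
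\end{proof}

\subsection{Uniqueness of measures on $\Sigma$}

For probability vectors $p,q$ of the same length, put $\chi_{p,q}(t)=\sum_jp_j^{1/2-\ri t}q_j^{1/2+\ri t}$. This family of functions contains $1$. It is stable under products (take tensor products of the vectors) and under complex conjugation (exchange $p$ and $q$).

\begin{lem}\label{lem:unique}
For all $p,q$, there are $u_n\in\cU(N)$ such that $c_t(u_n)\to\chi_{p,q}(t)$ for every $t\in\R$. A complex Borel measure $\mu$ on $\Sigma$ is determined by the numbers $\int c_\bt(u)\,\rd\mu(\bt)$, $u\in\cU(N)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:eigen}$(\rm i)$ to $p$ and to $q$, to get $v_n^j$ and $w_n^j$ respectively. Put $a_n^j=w_n^{j*}v_n^j$, and define a unitary by $u_n^*=\sum_ja_n^j$. The vectors $a_n^j\xi$ are pairwise orthogonal. Moreover, $\|a_n^j\xi\|^2\to p_j$ and $(\Delta^{1/2}-(q_j/p_j)^{1/2})a_n^j\xi\to0$. Since $r\mapsto r^{1+2\ri t}$ is Lipschitz on $\R^*_+$, \eqref{eq:ct} gives $c_t(u_n)\to\sum_jp_j(q_j/p_j)^{1/2+\ri t}$.

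By dominated convergence, the given numbers determine the integrals of all the functions $\bt\mapsto\prod_i\chi_{p,q}(t_i)$. These functions separate the points of $\Sigma$. Indeed, take $p=(\varepsilon,1-\varepsilon)$ and $q=(\varepsilon\lambda,1-\varepsilon\lambda)$, and put $z_i=\frac12+\ri t_i$. The derivative of the product at $\varepsilon=0$ is $\sum_i(\lambda^{z_i}-z_i\lambda-1+z_i)$. By linear independence of the power functions, this function of $\lambda>0$ determines $\bt$. A separating family of continuous functions on a Polish space generates the Borel $\sigma$-algebra. As our family is multiplicative and stable under conjugation, the functional monotone class theorem applies.
\end{proof}

\section{Structure of bicentralizer spaces}

In this section, $\pi$ is a representation of $\cU(N)$ on $H$. By \eqref{eq:PS}, a vector $\eta$ lies in the closed subspace $\rB(\pi,\varphi)$ exactly when $\Omega_\eta(\delta)\to0$ as $\delta\to0$. We denote by $e$ the orthogonal projection onto $\rB(\pi,\varphi)$. The first part of the next proposition adapts Connes' argument for the independence of the state, see \cite{AHHM18}.

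\begin{prop}\label{prop:basic}
\leavevmode
\begin{itemize}
\item[$(\rm i)$] Evaluation at any $\psi\in\cS$ is a linear bijection from the space of continuous equivariant maps $F:\cS\to H$ onto $\rB(\pi,\psi)$. The norm $\|F(\psi)\|$ does not depend on $\psi$.
\item[$(\rm ii)$] For every $\delta>0$, the projection $e$ lies in the strongly closed convex hull of $\pi(\cU_\delta)$.
\end{itemize}
\end{prop}

\begin{proof}
$(\rm i)$ We may take $\psi=\varphi$. Clearly $F(\varphi)\in\rB(\pi,\varphi)$. Since the orbit of $\varphi$ is dense, $\|F(\cdot)\|$ is constant and evaluation is injective. Conversely, let $\eta\in\rB(\pi,\varphi)$. If $\|u\xi u^*-v\xi v^*\|\leq\delta$, then $v^*u\in\cU_\delta$, and so $\|\pi(u)\eta-\pi(v)\eta\|\leq\Omega_\eta(\delta)$. Hence $u\varphi u^*\mapsto\pi(u)\eta$ is well defined and uniformly continuous, and it extends to $\cS$.

$(\rm ii)$ Let $\mathcal C$ be the intersection over $\delta>0$ of these closed convex hulls. It is a weakly compact convex semigroup of contractions, stable under the adjoint, and it fixes $\rB(\pi,\varphi)$ pointwise. Suppose that $\eta$ is fixed by $\mathcal C$ and that $\|[u_n,\xi]\|\to0$. All weak cluster points of $(\pi(u_n))_n$ lie in $\mathcal C$. So $\pi(u_n)\eta\to\eta$ weakly, hence in norm. Thus $e$ is the projection onto the fixed vectors of $\mathcal C$, and $e\in\mathcal C$ by the Alaoglu--Birkhoff ergodic theorem.
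\end{proof}

We call $\eta\in H$ a \emph{Lipschitz vector} if there is $R\geq0$ such that $\|\pi(u)\eta-\eta\|\leq R\|[u,\xi]\|$ for all $u\in\cU(N)$. The following lemma is an equivariant relative of Kirszbraun's extension theorem. Symmetric Markov operators also play a role in \cite{Zh26}, through a recurrence argument.

\begin{lem}\label{lem:lip}
The Lipschitz vectors are dense in $\rB(\pi,\varphi)$.
\end{lem}

\begin{proof}
Let $\eta\in\rB(\pi,\varphi)$ and $\varepsilon>0$. Choose $\delta>0$ with $\Omega_\eta(\delta)\leq\varepsilon$, and put $R=2\|\eta\|/\delta$. Let $\pi_0$ denote conjugation on $\rL^2(N)$. Then
\begin{equation}\label{eq:almost}
\|\pi(u)\eta-\eta\|^2\leq\varepsilon^2+R^2\|\pi_0(u)\xi-\xi\|^2\quad\text{for all }u\in\cU(N).
\end{equation}
For $\zeta\in H$ and a finitely supported function $m:\cU(N)\to[0,\infty)$, put
$$\Phi(\zeta,m)=\|\zeta-\eta\|^2+\sum_um(u)\left(\|\pi(u)\zeta-\zeta\|^2-R^2\|\pi_0(u)\xi-\xi\|^2\right).$$

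Fix $m$. In the convolution algebra $\ell^1(\cU(N))$ of the underlying discrete group, consider $L=\sum_um(u)(2\delta_1-\delta_u-\delta_{u^*})$. We have
$$\Phi(\zeta,m)=\|\zeta-\eta\|^2+\langle\pi(L)\zeta,\zeta\rangle-R^2\langle\pi_0(L)\xi,\xi\rangle.$$
Write $L=c(1-\nu_0)$ with $c\geq0$ and $\nu_0$ a symmetric probability measure. Then
$$\nu=(1+L)^{-1}=\frac1{1+c}\sum_{n\geq0}\Big(\frac c{1+c}\Big)^n\nu_0^{*n}$$
is also a symmetric probability measure. Put $\zeta=\pi(\nu)\eta$, so that $\|\zeta\|\leq\|\eta\|$ and $\pi(L)\zeta=\eta-\zeta$. Using \eqref{eq:almost} and the inequality $1-(1+x)^{-1}\leq x$ for $x\geq0$, we get
\begin{align*}
\|\zeta-\eta\|^2+\langle\pi(L)\zeta,\zeta\rangle&=\langle\eta-\zeta,\eta\rangle=\frac12\sum_u\nu(u)\|\pi(u)\eta-\eta\|^2\\
&\leq\frac{\varepsilon^2}2+R^2\langle(1-\pi_0(\nu))\xi,\xi\rangle\leq\frac{\varepsilon^2}2+R^2\langle\pi_0(L)\xi,\xi\rangle.
\end{align*}
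So for every $m$, the ball of radius $\|\eta\|$ contains a vector $\zeta$ with $\Phi(\zeta,m)\leq\varepsilon^2/2$.

This ball is weakly compact. The function $\Phi$ is convex and weakly lower semicontinuous in $\zeta$, and affine in $m$. By the minimax theorem \cite{Fa53}, a single $\zeta$ satisfies $\Phi(\zeta,m)\leq\varepsilon^2/2$ for all $m$. Taking $m=0$ gives $\|\zeta-\eta\|\leq\varepsilon$. Taking $m=T\delta_u$ with $T\to\infty$ shows that $\zeta$ is Lipschitz with constant $R$.
\end{proof}

\section{Bicentralizers of bimodules}

\begin{thm}\label{thm:bim}
Let $X$ be a bimodule and put $K=\rB(X,\varphi)$. There is a projection valued measure $P$ on $\R$, acting on $K$, with the following properties.
\begin{itemize}
\item[$(\rm i)$] Put $\beta_\lambda=\int\lambda^{\ri t}\,\rd P(t)$. Then $a_n\eta-\lambda^{1/2}(\beta_\lambda\eta)a_n\to0$ for all $\eta\in K$ and $(a_n)_n\in\cA_\lambda$.
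\item[$(\rm ii)$] The formula $V(a\xi\otimes\eta)=a\eta$ defines an isometric bimodule map $V:\cM(P)\to X$. In particular, the closed span of $NK$ is a sub-bimodule, and for $a,b\in N$ and $\eta,\zeta\in K$,
$$\langle a\eta b,\zeta\rangle=\int_\R\langle a\xi\sigma_t(b),\xi\rangle\,\rd\langle P(t)\eta,\zeta\rangle.$$
\item[$(\rm iii)$] The projections $P(E)$, extended by zero on $K^\perp$, belong to the von Neumann algebra generated by the two actions of $N$.
\end{itemize}
\end{thm}

\begin{proof}
Since $\cA_1$ is spanned by its unitaries, $[a_n,\eta]\to0$ for all $(a_n)_n\in\cA_1$ and $\eta\in K$. We proceed through three claims. The first one transposes the construction of the flow in \cite{AHHM18} to bimodules.

\begin{claim}\label{claim:flow}
There is a strongly continuous unitary group $(\beta_\lambda)_{\lambda>0}$ on $K$ that satisfies the relation in $(\rm i)$. For every $\lambda$-row and every $\eta\in K$,
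\begin{equation}\label{eq:flow}
\beta_\lambda\eta=\lim_n\lambda^{-1/2}\sum_jw_n^j\eta w_n^{j*}.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:flow}]
Fix a $\lambda$-row, and let $\eta_n$ be the $n$th term in \eqref{eq:flow}. Take $(a_n)_n\in\cA_\lambda$. For all sequences of indices $n_l,m_l\to\infty$, we have $(w_{n_l}^{j*}a_{m_l})_l\in\cA_1$. Therefore
$$a_m\eta-\lambda^{1/2}\eta_na_m=\sum_jw_n^j\,[w_n^{j*}a_m,\eta]\to0\quad\text{as }n,m\to\infty.$$
Apply this to $a_m=w_m^i$, multiply on the right by $w_m^{i*}$ and sum over $i$. We find that $(\eta_n)_n$ is Cauchy. Its limit $\beta_\lambda\eta$ satisfies the relation in $(\rm i)$, which in turn implies \eqref{eq:flow} for every $\lambda$-row.

If $(b_n)_n\in\cA_1$, the relation for $w_n^j$ and for $b_nw_n^j$ gives $[b_n,\beta_\lambda\eta]w_n^j\to0$. Multiplying by $w_n^{j*}$ and summing, we get $\beta_\lambda\eta\in K$. The products of a $\lambda$-row and a $\mu$-row form a $\lambda\mu$-row. So \eqref{eq:flow} gives $\beta_\lambda\beta_\mu=\beta_{\lambda\mu}$, and clearly $\beta_1=1$.

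Let $F$ be the continuous equivariant map with $F(\varphi)=\eta$. For $0<\lambda<1$, the proof of Lemma \ref{lem:eigen} with $p=(\lambda,1-\lambda)$ shows that $\beta_\lambda\eta=\lambda^{-1/2}s_1^*F(\psi_p)s_1$. This is continuous in $\lambda$, and the group law gives continuity on all of $\R^*_+$. Finally, take $v_n^j$ as in Lemma \ref{lem:eigen}$(\rm i)$ with $p_j=1/d$. Right multiplication by a co-isometry is isometric, so
$$\|\eta\|^2=\sum_j\|v_n^j\eta\|^2\to\|\beta_{1/d}\eta\|^2.$$
Hence $\beta_\lambda$ is unitary for rational $\lambda$, and then for all $\lambda$ by continuity.
\end{proof}

Stone's theorem now provides $P$. Every bimodule endomorphism of $X$ preserves $K$ and, by \eqref{eq:flow}, commutes with $\beta$. This proves $(\rm i)$ and $(\rm iii)$.

\begin{claim}\label{claim:lip}
If $\eta\in K$ is Lipschitz with constant $R$, then for all $b\in N$ and $\mu>0$,
\begin{equation}\label{eq:key}
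\|\eta b-\mu^{1/2}b\,\beta_\mu\eta\|\leq2R\,\|\xi b-\mu^{1/2}b\xi\|=2R\,\|(\Delta^{1/2}-\mu^{1/2})b\xi\|.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:lip}]
For $a=a^*$, apply the Lipschitz estimate to $\exp(\ri sa)$, divide by $s$ and let $s\downarrow0$. This gives $\|[a,\eta]\|\leq R\|[a,\xi]\|$. For arbitrary $a\in N$, we have $\|[a^*,\xi]\|=\|[a,\xi]\|$, so taking real and imaginary parts yields $\|[a,\eta]\|\leq2R\|[a,\xi]\|$. Apply this to $a=bw_n^j$, where $(w^j)_j$ is a $\mu$-row. Up to terms tending to zero, the two commutators are
$$-(\eta b-\mu^{1/2}b\,\beta_\mu\eta)w_n^j\quad\text{and}\quad-(\xi b-\mu^{1/2}b\xi)w_n^j.$$
It remains to square and sum over $j$, using $\sum_j\|\zeta w_n^j\|^2=\|\zeta\|^2$.
\end{proof}

The third claim is the positive solution of Connes' bicentralizer problem, first obtained in \cite{HM26}.

\begin{claim}\label{claim:abs}
We have $\rB(\rL^2(N),\varphi)=\C\xi$.
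\end{claim}

\begin{proof}[Proof of Claim \ref{claim:abs}]
Let $X=\rL^2(N)$. Since $\sigma_t$ preserves each $\cA_\lambda$, the unitary $\Delta^{\ri t}$ preserves $K$ and commutes with $\beta$. Let $\eta\in K$ be Lipschitz with constant $R$. Pair the vector on the left of \eqref{eq:key} with $\xi$, and apply the modular conjugation $J$ to the vector in the middle. For $\zeta=b^*\xi$, we obtain
$$|\langle\eta,\Delta^{1/2}\zeta\rangle-\mu^{1/2}\langle\beta_\mu\eta,\zeta\rangle|\leq2R\,\|(1-\mu^{1/2}\Delta^{1/2})\zeta\|.$$
As $N\xi$ is a core, this holds for all $\zeta$ in the domain of $\Delta^{1/2}$. Let $r>1$ and $\varepsilon>0$, and take $\zeta=1_{[r,r+\varepsilon]}(\Delta^{1/2})\eta$ and $\mu=r^{-2}$. Then $\langle\eta,\Delta^{1/2}\zeta\rangle\geq r\|\zeta\|^2$, while $|\langle\beta_\mu\eta,\zeta\rangle|=|\langle\beta_\mu\zeta,\zeta\rangle|\leq\|\zeta\|^2$. It follows that
$$(r-r^{-1})\|\zeta\|^2\leq2R\,\varepsilon r^{-1}\|\zeta\|.$$
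So the spectral measure of $\Delta^{1/2}$ at $\eta$ gives mass at most $4R^2\varepsilon^2/(r^2-1)^2$ to $[r,r+\varepsilon]$. By subdividing intervals, we see that it vanishes on $(1,\infty)$. Lemma \ref{lem:lip} then gives $1_{(1,\infty)}(\Delta)K=0$. Since $JK=K$, we also have $1_{(0,1)}(\Delta)K=0$. Thus $K\subset\ker(\Delta-1)=\overline{N_\varphi\xi}$.

Let $p\in N_\varphi$ be a nonzero projection and put $\lambda=\varphi(p)$. Choose an isometry $s\in N$ with $ss^*=p$. The state $\psi=\lambda^{-1}s^*\varphi s$ is faithful, and $\xi_\psi=\lambda^{-1/2}s^*\xi s$. Take unitaries $u_n$ with $u_n\psi u_n^*\to\varphi$. The co-isometries $v_n=u_ns^*$ define an element of $\cA_\lambda$, and $v_n^*v_n=p$. For $\eta\in K$, Claim \ref{claim:flow} gives $\|p\eta\|^2=\|v_n\eta\|^2\to\varphi(p)\|\eta\|^2$. By polarization, $\langle\eta,p\xi\rangle=\varphi(p)\langle\eta,\xi\rangle$. Hence a vector of $K$ that is orthogonal to $\xi$ is orthogonal to $N_\varphi\xi$, and so it is zero.
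\end{proof}

We return to an arbitrary $X$ and prove $(\rm ii)$. For $\eta\in K$, let $\omega=\langle\,\cdot\,\eta,\eta\rangle\in N_*^+$. The functional associated in the same way with $u\eta u^*$ is $u\omega u^*$. So \eqref{eq:PS} shows that $\xi_\omega\in\rB(\rL^2(N),\varphi)$, and $\omega=\|\eta\|^2\varphi$ by Claim \ref{claim:abs}. After polarization, this says that $V$ is isometric. It clearly intertwines the left actions, so it only remains to check that
\begin{equation}\label{eq:right}
\eta b=V((\xi\otimes\eta)\cdot b)\quad\text{for all }\eta\in K\text{ and }b\in N.
\end{equation}
By Lemma \ref{lem:lip}, we may assume that $\eta$ is Lipschitz. By passing to Fej\'er means for $\sigma$, we may assume that $b\xi$ has compact spectral support for $h=\log\Delta$.

Fix $n\geq1$. For $j\in\Z$, put $f_j(s)=\max(0,1-|ns-j|)$ and $\mu_j=\exp(j/n)$. Since $f_j$ is the Fourier transform of an integrable function, there is $b_j\in N$ with $b_j\xi=f_j(h)b\xi$. We have $\sum_jb_j=b$ and $\sum_j\|b_j\xi\|^2\leq\|b\xi\|^2$. For a constant $C$ independent of $n$, at most $Cn$ of the $b_j$ are nonzero, and $\|(\Delta^{1/2}-\mu_j^{1/2})b_j\xi\|\leq Cn^{-1}\|b_j\xi\|$. By \eqref{eq:key} and the Cauchy--Schwarz inequality,
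$$\Big\|\eta b-V\Big(\sum_j\mu_j^{1/2}f_j(h)b\xi\otimes\beta_{\mu_j}\eta\Big)\Big\|\leq\frac{2RC}n\sum_j\|b_j\xi\|\leq\frac{2RC^{3/2}}{\sqrt n}\|b\xi\|.$$
As $n\to\infty$, the functions $(s,t)\mapsto\sum_jf_j(s)\mu_j^{1/2+\ri t}$ converge pointwise to $\exp((\frac12+\ri t)s)$, and they are uniformly bounded for $s$ in a compact set. So the argument of $V$ converges to
$$\int\Delta^{1/2+\ri t}b\xi\otimes\rd P(t)\eta=\int\xi\sigma_t(b)\otimes\rd P(t)\eta=(\xi\otimes\eta)\cdot b.$$
This proves \eqref{eq:right}.
\end{proof}

\section{Bicentralizers of arbitrary representations}

\subsection{Reduction to multimodules}

The following auxiliary result combines Olshanski's passage from unitaries to contractions \cite{Ol78} with the structure theory of nonlinear completely positive maps \cite{AC86,Ar87}. We give the whole argument, since we need the resulting actions to be normal.

\begin{prop}\label{prop:multi}
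Every representation of $\cU(N)$ is contained in a direct sum of representations $\pi_X$, where $X$ is a multimodule.
\end{prop}

\begin{proof}
\emph{Extension to contractions.} Unitaries are strongly dense in the isometries of $N$. Indeed, let $v$ be an isometry and take projections $p_n\uparrow1$ with $p_n\neq1$. Then $1-p_n\sim1-vp_nv^*$, so $vp_n$ extends to a unitary. The metric $\|(u-v)\xi\|$ on $\cU(N)$ is left invariant and defines the strong topology, so the orbit maps of $\pi$ are uniformly continuous for it. Hence $\pi$ extends to a strongly continuous multiplicative map from the isometries of $N$ to those of $H$.

We may assume that $\pi$ has a cyclic vector $\eta$. Fix isometries $s_1,s_2\in N$ with orthogonal ranges. Every contraction $a\in N$ equals $v^*w$ for two isometries, for example $v=s_1$ and $w=s_1a+s_2(1-a^*a)^{1/2}$. Put
$$f(a)=\langle\pi(w)\eta,\pi(v)\eta\rangle.$$
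This does not depend on the choice of $v$ and $w$. Indeed, if $v^*w=v'^*w'$, the rows $(v\ w)$ and $(v'\ w')$ have the same absolute value. So there is a partial isometry $z\in N$ with $zv=v'$ and $zw=w'$ whose initial projection fixes $v$ and $w$. The isometry $y=s_1z+s_2(1-z^*z)$ then satisfies $yv=s_1v'$ and $yw=s_1w'$, which gives the assertion. The function $f$ is $*$-strongly continuous on the unit ball, and $f(u)=\langle\pi(u)\eta,\eta\rangle$ for $u\in\cU(N)$.

We apply functions to matrices entry by entry. Let $A=(a_{ij})$ be a positive matrix over $N$ with contractive entries. We show that $f(A)\geq0$. As $N$ is properly infinite, we can write $a_{ij}=b_i^*b_j$ with $b_i\in N$. Take isometries $s_0$ and $s_{i,l}$, $1\leq l\leq n$, with pairwise orthogonal ranges. The isometries $v_{i,l}=s_0b_i+s_{i,l}(1-a_{ii})^{1/2}$ satisfy $v_{i,l}^*v_{j,l'}=a_{ij}$ whenever $(i,l)\neq(j,l')$. For $\zeta_i=\frac1n\sum_l\pi(v_{i,l})\eta$, we get $\langle\zeta_j,\zeta_i\rangle=f(a_{ij})+O(1/n)$. So $f(A)$ is a limit of Gram matrices.

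\emph{Homogeneous components.} We use Schoenberg's theorem \cite{Sc42}: a continuous function on $[-1,1]$ that sends every Gram matrix of real unit vectors to a positive matrix is a power series with summable nonnegative coefficients. For $A$ as above and a scalar vector $c$, it applies to $x\mapsto\langle f(xA)c,c\rangle$, because the tensor product of $A$ with a Gram matrix is positive. Every contraction $a$ is an entry of the positive matrix $\left(\begin{smallmatrix}1&a\\a^*&1\end{smallmatrix}\right)$. By polarization and uniqueness of the coefficients, we obtain functions $f_k$ with
$$f(xa)=\sum_{k\geq0}x^kf_k(a),\qquad f_k(A)\geq0,\qquad|f_k(a)|\leq f_k(1),\qquad\sum_kf_k(1)=\|\eta\|^2.$$
Each $f_k$ is homogeneous of degree $k$ for real scalars, and we extend it to $N$ by homogeneity. It is $*$-strongly continuous on bounded sets, by Vitali's theorem applied to these power series. The function $f_0$ is a nonnegative constant. By uniqueness of the GNS construction, it suffices to show that for $k\geq1$, the restriction of $f_k$ to $\cU(N)$ is a finite sum of functions $\langle\pi_X(\cdot)\zeta,\zeta\rangle$.

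\emph{Polarization.} Call $G:N^m\to\C$ \emph{completely positive} if $G(A_1,\dots,A_m)\geq0$ for all positive matrices $A_i$ over $N$ of the same size. In that case, $G(a_1+b,a_2,\dots)-G(a_1,a_2,\dots)$ is completely positive as a function of $m+1$ variables. To see this, evaluate $G$ at
$$\begin{pmatrix}A_1+B&A_1\\A_1&A_1\end{pmatrix},\quad\begin{pmatrix}A_2&A_2\\A_2&A_2\end{pmatrix},\quad\dots$$
and compress by the row $(1,-1)$. In particular, $G$ is increasing in each variable on positive matrices.

Write $(\partial_bg)(a)=g(a+b)-g(a)$. By induction, the functions $G_m(a_0,\dots,a_m)=(\partial_{a_1}\cdots\partial_{a_m}f_k)(a_0)$ are completely positive. For positive matrices $A_0,\dots,A_{k+1}$ with sum $A$, we get
$$0\leq G_{k+1}(A_0,\dots,A_{k+1})\leq G_{k+1}(A,\dots,A)=0,$$
because $x\mapsto f_k(xA)$ is a polynomial of degree at most $k$. Using $2\times2$ matrices again, we conclude that $G_{k+1}=0$. Since $\partial_{a+b}=\partial_a+\partial_b+\partial_a\partial_b$, the function $G=\frac1{k!}G_k(0,\cdot)$ is additive in each variable. By continuity it is real multilinear, and $G(a,\dots,a)=f_k(a)$.

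Write $G=\sum_{I\subset\{1,\dots,k\}}G^I$, where $G^I$ is linear in the variables indexed by $I$ and antilinear in the others. For positive matrices $A_i$, the function
$$\T^k\ni z\mapsto\langle G(z_1A_1,\dots,z_kA_k)c,c\rangle$$
is positive definite, and the numbers $\langle G^I(A_1,\dots,A_k)c,c\rangle$ are Fourier coefficients of it. So $G^I$ is completely positive. It therefore defines a positive functional on the algebraic tensor product of $|I|$ copies of $N$ and $k-|I|$ copies of the conjugate algebra $\overline N$. This $*$-algebra is spanned by unitaries, so it acts by bounded operators in the GNS representation. Each tensor factor acts normally, since $G^I$ is $*$-strongly continuous on bounded sets. We obtain a multimodule $X$ and a vector $\zeta\in X$ with $G^I(u,\dots,u)=\langle\pi_X(u)\zeta,\zeta\rangle$.
\end{proof}

\subsection{Matching left and right actions}

Let $X$ be a multimodule with $k$ left and $k'$ right actions. Each pair $(\ell_i,r_j)$ turns $X$ into a bimodule, to which Theorem \ref{thm:bim} applies. Let $\pi_{ij}(u)=\ell_i(u)r_j(u^*)$, let $e_{ij}$ be the projection onto $\rB(\pi_{ij},\varphi)$, and let $P_{ij}$ be the associated measure on $\R$. Let $z_{ij}$ be the projection onto the closed span of $\ell_i(N)e_{ij}X$. By Theorem \ref{thm:bim}, all these projections lie in $A_{ij}=(\ell_i(N)\cup r_j(N))''$, and $z_{ij}$ is the central support of $e_{ij}$ in $A_{ij}$. In particular, $z_{ij}$ commutes with all the actions.

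The proof of the next result is modelled on the Schwinger--Dyson recursion for integrals over the unitary groups.

\begin{prop}\label{prop:match}
If $k\neq k'$, then $\rB(\pi_X,\varphi)=0$. If $k=k'$, put
$$K_s=e_{1s(1)}\cdots e_{ks(k)}X,\qquad X_s=z_{1s(1)}\cdots z_{ks(k)}X\qquad(s\in\mathfrak S_k).$$
Then the $X_s$ are pairwise orthogonal, and $\rB(\pi_X,\varphi)=\bigoplus_sK_s$. Let $Q_s$ be the joint spectral measure of $P_{1s(1)},\dots,P_{ks(k)}$ on $K_s$. After renumbering the right actions by $s$, there is an isomorphism $X_s\cong\cM(Q_s)$ that sends $\eta\in K_s$ to $\xi^{\otimes k}\otimes\eta$.

The bicentralizer space of any model $\cM(Q)$ equals $\xi^{\otimes k}\otimes K$.
\end{prop}

\begin{proof}
Let $(E_{pq})$ be matrix units for a unital copy of $\Mat_d(\C)$ in $N$, and let $\rd w$ be the Haar measure of its unitary group. For $i\neq i'$, we have
\begin{equation}\label{eq:flip}
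\Big\|\int\ell_i(w)\ell_{i'}(w^*)\,\rd w\Big\|=\frac1d\Big\|\sum_{p,q}\ell_i(E_{pq})\ell_{i'}(E_{qp})\Big\|\leq\frac1d,
\end{equation}
since the sum is a unitary. By Lemma \ref{lem:eigen}$(\rm iii)$, we may arrange that all these $w$ lie in $\cU_\delta$.

Let $\zeta\in e_{ij}X$ and $\zeta'\in e_{i'j}X$ with $i\neq i'$. As $\delta\to0$, uniformly for $w\in\cU_\delta$,
$$\langle\zeta,\zeta'\rangle=\langle r_j(w)\zeta,r_j(w)\zeta'\rangle=\langle\ell_i(w)\ell_{i'}(w^*)\zeta,\zeta'\rangle+o(1).$$
So \eqref{eq:flip} gives $e_{i'j}e_{ij}=0$. Since $e_{i'j}$ commutes with $\ell_i(N)$, we get $e_{i'j}z_{ij}=0$. Since $z_{ij}$ commutes with $\ell_{i'}(N)$, we get $z_{i'j}z_{ij}=0$. This proves that the $X_s$ are orthogonal.

Now take $\eta\in\rB(\pi_X,\varphi)$, and put $\dot\pi(a)=\sum_i\ell_i(a)-\sum_jr_j(a)$. For a selfadjoint sequence $(a_n)_n\in\cA_1$ and $x>0$, Taylor's formula gives
$$x\|\dot\pi(a_n)\eta\|\leq\|\pi_X(\exp(\ri xa_n))\eta-\eta\|+Cx^2,$$
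with $C$ independent of $n$ and $x$. Letting $n\to\infty$ and then $x\to0$, we get $\dot\pi(a_n)\eta\to0$. By linearity, this holds on all of $\cA_1$. Therefore, for fixed $i$, the vector
$$\ell_i(u)\dot\pi(u^*)\eta=\eta+\sum_{i'\neq i}\ell_i(u)\ell_{i'}(u^*)\eta-\sum_j\pi_{ij}(u)\eta$$
tends to zero uniformly for $u\in\cU_{2\delta}$ as $\delta\to0$.

By Proposition \ref{prop:basic}$(\rm ii)$ for $\bigoplus_j\pi_{ij}$, there is a finitely supported probability measure $\nu$ on $\cU_\delta$ with $\|\pi_{ij}(\nu)\eta-e_{ij}\eta\|\leq\delta$ for all $j$. Average the last identity over $u=wv$, where $v$ has law $\nu$ and $w$ is independent and as above. Since
$$\ell_i(wv)\ell_{i'}(v^*w^*)=\ell_{i'}(v^*)\,\ell_i(w)\ell_{i'}(w^*)\,\ell_i(v),$$
the average of the first sum has norm at most $k\|\eta\|/d$. The average of $\pi_{ij}(wv)\eta$ tends to $e_{ij}\eta$ as $\delta\to0$, uniformly in $d$. We conclude that
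\begin{equation}\label{eq:SD}
\eta=\sum_je_{ij}\eta\quad\text{for every }i.
\end{equation}
The conjugate multimodule has left and right actions exchanged, so also $\eta=\sum_ie_{ij}\eta$ for every $j$. Summing both identities gives $k\eta=k'\eta$, which settles the case $k\neq k'$.

Let $k=k'$. Applying \eqref{eq:SD} for each $i$, we get $\eta=\sum_se_{1s(1)}\cdots e_{ks(k)}\eta$, where $s$ runs over all maps from $\{1,\dots,k\}$ to itself. For $i\neq i'$, the projections $e_{ij}$ and $e_{i'j'}$ commute if $j\neq j'$ and are orthogonal if $j=j'$. So only permutations contribute, and $\eta\in\bigoplus_sK_s$. Conversely, $K_s\subset\rB(\pi_X,\varphi)$ because $\pi_X(u)=\prod_i\pi_{is(i)}(u)$.

The algebras $A_{1s(1)},\dots,A_{ks(k)}$ commute. Hence $K_s$ generates the multimodule $X_s$, and Theorem \ref{thm:bim}$(\rm ii)$ gives, for $\eta,\zeta\in K_s$,
\begin{equation}\label{eq:coeff}
\Big\langle\prod_i\ell_i(a_i)r_{s(i)}(b_i)\,\eta,\zeta\Big\rangle=\int_{\R^k}\prod_i\langle a_i\xi\sigma_{t_i}(b_i),\xi\rangle\,\rd\langle Q_s(t)\eta,\zeta\rangle.
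\end{equation}
These are also the coefficients of the generating subspace $\xi^{\otimes k}\otimes K_s$ of $\cM(Q_s)$. This gives the isomorphism.

Finally, let $X=\cM(Q)$. Then $K_{\mathrm{id}}$ contains $\xi^{\otimes k}\otimes K$, which generates $X$ under the left actions. So $X_{\mathrm{id}}=X$. By \eqref{eq:coeff} with $b_i=1$, a vector of $K_{\mathrm{id}}$ that is orthogonal to $\xi^{\otimes k}\otimes K$ is orthogonal to $X$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:D}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
$(\rm i)$ By Proposition \ref{prop:basic}$(\rm i)$, we can define $\beta_{\psi,\varphi}F(\varphi)=F(\psi)$ for every continuous equivariant map $F$. All the required properties follow.

$(\rm ii)$ We first construct $P^\varphi$ such that
\begin{equation}\label{eq:hecke}
\langle\pi(u)\eta,\zeta\rangle=\int_\Sigma c_\bt(u)\,\rd\langle P^\varphi(\bt)\eta,\zeta\rangle\quad\text{for }u\in\cU(N),\ \eta,\zeta\in\rB(\pi,\varphi).
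\end{equation}
For $\pi=\pi_X$, take the direct sum of the images in $\Sigma$ of the measures $Q_s$. Then \eqref{eq:hecke} follows from \eqref{eq:coeff} and the orthogonality of the $X_s$. The construction passes to direct sums. Suppose that \eqref{eq:hecke} holds for $\pi$, and let $T$ commute with $\pi$. Then $T$ and $T^*$ preserve $\rB(\pi,\varphi)$, and Lemma \ref{lem:unique} shows that the measures $\langle P^\varphi(\cdot)T\eta,\zeta\rangle$ and $\langle P^\varphi(\cdot)\eta,T^*\zeta\rangle$ are equal. Thus
\begin{equation}\label{eq:bicom}
P^\varphi(E)e\in\pi(\cU(N))''\quad\text{for every Borel set }E\subset\Sigma.
\end{equation}
So the construction also passes to subrepresentations. By Proposition \ref{prop:multi}, it applies to every $\pi$.

When $\psi_i=u_i\varphi u_i^*$, the formula in $(\rm ii)$ is \eqref{eq:hecke} for $u=u_2^*u_1$. It extends to all states by density and dominated convergence. Uniqueness follows from Lemma \ref{lem:unique}. By the chain rule in $(\rm i)$, the measure $\beta_{\psi,\varphi}P^\varphi\beta_{\psi,\varphi}^*$ has the property that characterizes $P^\psi$.

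$(\rm iii)$ This assertion also passes to direct sums and subrepresentations, so we may assume that $\pi=\pi_X$ and $\eta\in K_s$. The formula defining $\pi_X$ is strongly continuous on isometries. It therefore remains valid for isometries and co-isometries. By Theorem \ref{thm:bim}$(\rm i)$, the contractions $\ell_i(v_n)r_{s(i)}(v_n^*)$ converge pointwise on $K_s$ to $\int\lambda^{1/2+\ri t}\,\rd P_{is(i)}(t)$, and this operator preserves $K_s$. Now take the product over $i$.

$(\rm iv)$ By \eqref{eq:hecke}, a unitary between two bicentralizer spaces that intertwines the measures extends to an equivalence of the representations they generate. The converse follows from uniqueness. Any projection valued measure on $\Sigma$ lifts to measures $Q_k$ on the spaces $\R^k$, by listing each configuration in increasing order. By the last assertion of Proposition \ref{prop:match}, it is the invariant of $\bigoplus_k\pi_{\cM(Q_k)}$.

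By \eqref{eq:hecke}, the algebra $e\,\pi(\cU(N))''e$ is abelian. So if $\pi$ is irreducible and $e\neq0$, then $e$ has rank one and $P^\varphi$ is a point mass. Conversely, if $\rB(\pi,\varphi)$ is one-dimensional and cyclic, every operator commuting with $\pi$ is a scalar on it, and hence on $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
If $\kappa$ is positive definite, write $\kappa(\psi_1,\psi_2)=\langle F(\psi_1),F(\psi_2)\rangle$ for a continuous map $F$ with total range in a Hilbert space. The formula $\pi(u)F(\psi)=F(u\psi u^*)$ defines a representation of $\cU(N)$. Apply Theorem \ref{thm:A}$(\rm ii)$ with $\eta=\zeta=F(\varphi)$. Uniqueness is Lemma \ref{lem:unique}. The remaining assertions hold because each $c_\bt$ is positive definite and invariant under $\Aut(N)$.
\end{proof}

\section{The optimal rate}

\begin{lem}\label{lem:speed}
For all $u\in\cU(N)$ and $\bt\in\Sigma$, we have $2-2\Re c_\bt(u)\leq\cE(\bt)\|[u,\xi]\|^2$.
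\end{lem}

\begin{proof}
Let $\nu$ be the spectral measure of $\Delta^{1/2}$ at $u^*\xi$, so that $c_t(u)=\int r^{1+2\ri t}\,\rd\nu(r)$. The functions $1$ and $r$ are unit vectors in $\rL^2(\R^*_+,\nu)$, and their angle $\theta$ satisfies $\|[u,\xi]\|=2\sin(\theta/2)$. We may assume that $\theta>0$ and that $\bt$ is nonempty. The arc
$$\gamma_s(r)=\frac{\sin(\theta-s)+r\sin s}{\sin\theta},\qquad0\leq s\leq\theta,$$
joins $1$ to $r$ at unit speed, through positive unit vectors. The unit vector $\gamma_s^{1+2\ri t}$ has derivative $(1+2\ri t)\gamma_s^{2\ri t}\dot\gamma_s$, which is orthogonal to it and has norm $|1+2\ri t|$. Therefore $\Gamma_s=\bigotimes_i\gamma_s^{1+2\ri t_i}$ moves on the unit sphere at speed $L=\cE(\bt)^{1/2}\geq1$. The function $g(x)=2\sin(\min(x,\pi)/2)$ is concave and nondecreasing on $[0,\infty)$, and $g(0)=0$. Hence $\|\Gamma_\theta-\Gamma_0\|\leq g(L\theta)\leq Lg(\theta)$. Since $\langle\Gamma_\theta,\Gamma_0\rangle=c_\bt(u)$, this is the assertion.
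\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $\zeta\in\rB(\pi,\varphi)$, formula \eqref{eq:hecke} and Lemma \ref{lem:speed} give
\begin{equation}\label{eq:upper}
\Omega_\zeta(\delta)^2\leq\delta^2\int\cE\,\rd\langle P^\varphi\zeta,\zeta\rangle.
\end{equation}
Take $\zeta=P^\varphi(\{\delta^2\cE\leq1\})\eta_0$. Let $x^2$ be the right hand side of \eqref{eq:upper}, with $x\geq0$, and let $y=\|\eta-\zeta\|$. Then $x^2+y^2=\Theta_\eta(\delta)$, and $\Omega_\eta(\delta)^2\leq(x+2y)^2\leq5\,\Theta_\eta(\delta)$.

For the lower bound, let $u$ be a unitary with $\|[u,\xi]\|<\delta$. By Proposition \ref{prop:basic}$(\rm ii)$, the operator $e\pi(u)e$ lies in the weakly closed convex hull of $\pi(\cU_\delta)$. Hence
\begin{equation}\label{eq:test}
\Omega_\eta(\delta)^2\geq2\|\eta\|^2-2\Re\int c_\bt(u)\,\rd\mu(\bt).
\end{equation}
If $p$ is proportional to $(\exp(r),1)$ and $q$ is proportional to $(1,\exp(r))$, then $\chi_{p,q}(t)=\cos(rt)/\cosh(r/2)$. With $r=2\delta/\sqrt n$, the $n$th power of this function converges to $\exp(-\delta^2(1+4t^2)/2)$. By Lemma \ref{lem:unique}, each of these powers is a pointwise limit of functions $c_t(u)$. Since $\|[u,\xi]\|^2=2-2c_0(u)$ and $2-2\exp(-\delta^2/2)<\delta^2$, for large $n$ the approximating unitaries are eventually allowed in \eqref{eq:test}. Applying dominated convergence twice, we obtain
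\begin{equation}\label{eq:lower}
\Omega_\eta(\delta)^2\geq2\|\eta-\eta_0\|^2+2\int\big(1-\exp(-\delta^2\cE/2)\big)\,\rd\mu.
\end{equation}
This is at least $\frac34\Theta_\eta(\delta)$, because $2(1-\exp(-s/2))\geq\frac34\min(1,s)$ for $s\geq0$. When $\eta=\eta_0$, the exact formula follows from \eqref{eq:upper}, \eqref{eq:lower} and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
View $\rL^2(N)$ as a sub-bimodule of $\rL^2(M)$. For $x\in M$, we have $[a_n,x\xi]=[a_n,x]\xi+x[a_n,\xi]$. So $x\xi\in\rB(\pi,\varphi)$ if and only if $x\in\rB(N\subset M,\varphi)$. For $u\in\cU_\delta$, we have $\|\pi(u)x\xi-uxu^*\xi\|\leq\delta\|x\|$. By Proposition \ref{prop:basic}$(\rm ii)$, the vector $e(x\xi)$ therefore lies in the closed convex set $\{y\xi\mid y\in M,\ \|y\|\leq\|x\|\}$. This identifies $\rB(\pi,\varphi)$. The degree is $1$ because $\rL^2(M)$ is a bimodule.

Let $x\in\rB(N\subset M,\varphi)$. If $u_n\varphi u_n^*\to\psi$ and $(w^j)_j$ is a $\lambda$-row, then Theorem \ref{thm:A}$(\rm i)$ and \eqref{eq:flow} give
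$$u_nxu_n^*\,\xi_\psi\to\beta_{\psi,\varphi}(x\xi),\qquad\sum_jw_n^jxw_n^{j*}\,\xi\to\beta^\varphi_\lambda(x\xi).$$
So the bounded sequences $u_nxu_n^*$ and $\sum_jw_n^jxw_n^{j*}$ converge strongly. Comparing with \eqref{eq:AHHM}, we see that their limits are $\beta_{\psi,\varphi}(x)$ and $\beta_\lambda^\varphi(x)$. In particular, $\mu_x=\langle P^\varphi(\cdot)x\xi,x\xi\rangle$.

Let $\Delta_{\psi,\varphi}$ be the relative modular operator on $\rL^2(N)$. It satisfies $\Delta_{\psi,\varphi}^{1/2+\ri t}a\xi=\xi_\psi^t\sigma_t(a)$. By Theorem \ref{thm:bim}$(\rm ii)$ and \eqref{eq:model}, the square of the left hand side of the desired inequality equals
$$\int_\R\|a\xi-\lambda^{1/2+\ri t}\xi^t_\psi\sigma_t(a)\|^2\,\rd\mu_x(t)=\int_\R\big\|\big(1-(\lambda\Delta_{\psi,\varphi})^{1/2+\ri t}\big)a\xi\big\|^2\,\rd\mu_x(t).$$
Now use $|1-r^{1+2\ri t}|\leq|1+2\ri t|\,|1-r|$ for $r>0$. By Theorem \ref{thm:B}, no smaller constant works, even for $\psi=\varphi$, $\lambda=1$ and unitary $a$.
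\end{proof}

\section{Representations of the automorphism group of $R_\infty$}

\begin{proof}[Proof of Application \ref{app:aut}]
Write $(N,\varphi)=(R_\infty,\varphi)$ as an infinite tensor product of matrix algebras with a product state. Let $F_l$ be the product of the first $l$ matrix algebras. Put $N_l=F_l'\cap N$, which is again a type $\III_1$ factor, and $\varphi_l=\varphi|_{N_l}$. For any representation $\pi$ of $\cU(N)$, let $e^{(l)}$ be the projection onto $\rB(\pi|_{\cU(N_l)},\varphi_l)$.

Let $\Pi$ be a representation of $\Aut(N)$, and put $\pi=\Pi\circ\Ad$. If $u_l\in\cU(N_l)\cap\cU_{1/l}$, then $\Ad(u_l)\to\mathrm{id}$, as one checks on the dense set of functionals $a\varphi$ with $a\in\bigcup_lF_l$. Proposition \ref{prop:basic}$(\rm ii)$ for $N_l$ then shows that $e^{(l)}\to1$ strongly.

Next, let $Y$ be an $N$-$N$-bimodule with $\rB(Y,\varphi)=0$. We show that $e^{(l)}Y=0$. The space $e^{(l)}Y$ is an $F_l$-$F_l$-bimodule. If it is nonzero, it contains a nonzero $F_l$-central vector $\eta$. Let $\tau$ be the tracial state of $F_l$. A bounded sequence in $N=F_l\otimes N_l$ asymptotically commutes with $\tau\otimes\varphi_l$ exactly when its matrix entries asymptotically commute with $\varphi_l$. So $\eta\in\rB(Y,\tau\otimes\varphi_l)$, which contradicts Theorem \ref{thm:A}$(\rm i)$.

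Let $X$ be a multimodule over $N$. Applying the previous paragraph to $Y=(1-z_{ij})X$, we get $e_{ij}^{(l)}\leq z_{ij}$. By Proposition \ref{prop:match} for $N_l$, the space $e^{(l)}X$ is zero if $k\neq k'$, and it is contained in $\bigoplus_sX_s$ if $k=k'$. Together with Proposition \ref{prop:multi} and the convergence $e^{(l)}\to1$, this shows that $\pi$ is contained in a direct sum of models. On a model,
$$\pi_{\cM(Q)}=\Pi_Q\circ\Ad,\qquad\text{where}\qquad\Pi_Q=\int\Pi_{t_1}\otimes\dots\otimes\Pi_{t_k}\otimes\rd Q(t).$$
Inner automorphisms are dense in $\Aut(R_\infty)$ \cite{KST92}. Hence $\Pi$ is contained in a direct sum $\widetilde\Pi$ of representations $\Pi_Q$.

As a multimodule over $N_l$, the space $\cM(Q)$ is the model of $1\otimes Q$ acting on $\rL^2(F_l)^{\otimes k}\otimes K$. By Proposition \ref{prop:match}, the range of $e^{(l)}$ in $\cM(Q)$ is therefore $(F_l\xi)^{\otimes k}\otimes K$. The corner of $\Pi_Q(\Aut(N))''$ by $e^{(l)}$ is contained in $\mathbf B((F_l\xi)^{\otimes k})\otimes Q''$. The latter is a matrix algebra over an abelian algebra, so the corner is of type I. Since $e^{(l)}\to1$, the representation $\Pi_Q$ is of type I. So are $\widetilde\Pi$ and $\Pi$.

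For a Borel set $E\subset\Sigma$, let $Z(E)$ be the operator that acts on each summand $\cM(Q)$ of $\widetilde\Pi$ as $1\otimes Q(E_k)$, where $E_k$ is the preimage of $E$ in $\R^k$. It commutes with $\widetilde\Pi$. It is also the strong limit of the operators $P^{\varphi_l}(E)e^{(l)}$. By \eqref{eq:bicom}, it thus lies in the center of $\widetilde\Pi(\Aut(N))''$. Consequently, an irreducible subrepresentation lies in the range of $Z(\{\bt\})$ for exactly one $\bt\in\Sigma$, and equivalent subrepresentations have the same $\bt$. On that range, $\widetilde\Pi$ is a multiple of $\Pi_{t_1}\otimes\dots\otimes\Pi_{t_k}$. This gives existence. The same argument applies to any direct sum of models, so it also gives uniqueness.
\end{proof}

\end{document}
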